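\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{df}{Definition}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\begin{document}

\title{On the Stability for All Time of the Vacuum Boundary of Atmospheres and Gaseous Stars under Spherically Symmetric Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study radial motions of an inviscid polytropic gas which either surrounds a solid planet ($1<\gamma\le2$) or is held together by its own gravity ($4/3<\gamma\le2$). We prove that the equilibria are stable, vacuum boundary included, in the class of entropy solutions. For all time, and whatever shocks appear, every shell of the gas stays uniformly close to its rest position, with a sharp bound. Away from the center, velocity and density obey pointwise upper bounds up to the vacuum. Global solutions in this class exist, so the result is unconditional. The proof uses a De Giorgi iteration at every depth below the surface.
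\end{abstract}

\section{Introduction}

A spherically symmetric gas under gravity obeys the compressible Euler equations
\begin{align}
&\partial_t(r^2\rho)+\partial_r(r^2\rho u)=0,\nonumber\\
&\partial_t(r^2\rho u)+\partial_r\big(r^2(\rho u^2+P)\big)=2rP-r^2\rho g\qquad(r>R_0),\label{euler}
\end{align}
with no mass flux through $r=R_0$. The unknowns are the density $\rho$ and the velocity $u$. The pressure and the gravity are
$$P=A\rho^\gamma,\qquad g=\frac{g_0+g_1m}{r^2},\qquad m(t,r)=\int_{R_0}^r\rho(t,r')r'^2dr'.$$
We drop the factor $4\pi$ from masses and energies, and we put $u=0$ where $\rho=0$. Two cases are treated together.

\medskip
{\bf Case A} (atmosphere of a planet): $R_0>0$, $g_0>0$, $g_1=0$, $1<\gamma\le2$.

{\bf Case S} (gaseous star): $R_0=0$, $g_0=0$, $g_1>0$, $4/3<\gamma\le2$.
\medskip

Put
$$\theta=\frac{\gamma-1}2,\qquad N=\frac{2\gamma}{\gamma-1}\ge4,$$
and choose the unit of density so that $A=\theta^2/\gamma$. The variable $\omega=\rho^\theta$ of \cite{MUK} satisfies
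$$\rho=\omega^{N-2},\qquad P=\frac\theta N\omega^N.$$
The sound speed is $\theta\omega$, and $w_\pm=\omega\pm u$ are Riemann invariants.

An equilibrium of radius $R$ is given by $u=0$ and
\begin{equation}
\frac\theta2\frac{d\bar\omega^2}{dr}=-\frac{g_0+g_1\bar m}{r^2}\quad(R_0<r<R),\qquad\bar\omega=0\quad(r\ge R).\label{equil}
\end{equation}
In Case A this means $\bar\omega^2=2g_0\theta^{-1}(1/r-1/R)$, with any $R>R_0$. In Case S we get the Lane--Emden stars, one for each total mass. We fix an equilibrium and call its mass $M$. The function $\bar\omega^2$ is nonincreasing, Lipschitz, and comparable to $R-r$ on $[R_0,R]$. The last property is the physical vacuum condition.\\

We recall what is known about motions near these equilibria.

The local theory of smooth solutions with a physical vacuum began with \cite{JM} and \cite{CS}. Makino \cite{M1} constructed, in Case A and for any given $T<\infty$, smooth solutions on $[0,T]$ whose free boundary follows a linear oscillation of sufficiently small amplitude. Results of this type for stars are in \cite{M2} and \cite{Jang}. They leave open what the free boundary does afterwards, when shocks may appear. For a viscous star it is controlled for all time, see \cite{LXZ}.

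Weak solutions were constructed, in various settings, in \cite{MT}, \cite{Tsuge}, \cite{LW}, \cite{CHWY}. Stability of stars in a distance defined by the energy was proved in \cite{Rein} and \cite{LS}, assuming that solutions exist. This assumption was removed for radial weak solutions in \cite{LWZ} and \cite{CCCY}. But the energy does not see the free boundary, since a thin shell can be sent to infinity at an arbitrarily small cost. Moreover the equations contain a mechanism which might produce such shells: a rising sound wave is amplified like $\bar\omega^{-(N-1)/2}$, and it can reach the surface as a shock. Thus these theorems do not exclude that a small disturbance, after many reflections, throws gas far away.\\

We shall exclude this. Label the shells of the gas by the mass $\mu\in(0,M]$ which they enclose, and put
$$r(t,\mu)=\min\{r\ |\ m(t,r)\ge\mu\},\qquad R_F(t)=r(t,M).$$
Then $R_F(t)$ is the free boundary. Let $\bar r(\mu)$ be the radius of the shell $\mu$ at equilibrium.\\

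{\bf Main Goal } {\it Suppose that the initial data have mass $M$, that $u$ and $\omega-\bar\omega$ are uniformly small at $t=0$, and that $R_F(0)$ is close to $R$. Then global entropy solutions exist, and all of them satisfy
$$r(t,\mu)=\bar r(\mu)+o(1),\qquad|u|+\omega\le\bar\omega+o(1)$$
uniformly for $0\le t<\infty$. In Case S the second estimate is asserted outside an arbitrarily small fixed ball around the center.}\\

Section 3 contains the precise statements, and Sections 4 and 5 the proof of stability. Solutions are constructed in the Appendix.

Let us explain the method. Near the surface a maximum principle is available, because gravity slows down rising gas. It needs, as a boundary condition, a pointwise bound just below the surface which does not deteriorate with time. The only quantity known not to deteriorate is the energy. So we must convert an energy bound into a pointwise bound, for solutions which have no regularity and may contain cavities.

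We do this by a De Giorgi iteration on the entropies of Lions, Perthame and Tadmor \cite{LPT}. Such iterations were used for scalar laws by Silvestre \cite{Sil} and by Serre and Silvestre \cite{SS}, and for the Euler equations with $\gamma=3$ by Golding \cite{Gol}. Our gain at each step comes from an interaction identity as in \cite{GP}. This gain degenerates for thin, fast gas. The remedy is to let the cut-off functions depend on the difference between the Eulerian and the Lagrangian coordinate. Thin, fast gas travels far while overtaking little mass, so it crosses these cut-offs only in the harmless direction.

{\bf Notational Remark} $C$ and $c$ denote large and small positive constants which may change from line to line. Pointwise statements on $\rho$ and $u$ hold almost everywhere.\hfill$\square$

\section{Analysis of the entropy inequalities and the energy}

Let $\nu$ be the probability measure on $[-1,1]$ with density proportional to $(1-s^2)^{(N-3)/2}$. We write $\langle\cdot\rangle$ for the mean with respect to $\nu$, so that $\langle s^2\rangle=1/N$, and we put $p=(N+1)/2$. For $0\le\sigma\le1$ we have, up to constant factors,
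\begin{equation}
\nu\{s>1-\sigma\}\asymp\sigma^{p-1},\qquad
\iint_{1-\sigma<s<s'}(s'-s)^2d\nu\,d\nu\asymp\sigma^{2p}.\label{nu}
\end{equation}
With $v=u+\omega s$, the weak entropy pairs of \cite{LPT} are
$$\eta^\psi=\rho\langle\psi(v)\rangle,\qquad q^\psi=\rho\langle(u+\theta\omega s)\psi(v)\rangle.$$
Since we shall reflect and rescale, we allow a general cross section.

\begin{df}
Let $\alpha(x)>0$ be locally Lipschitz, $\kappa=\alpha'/\alpha$, and let $g(t,x)$ be locally bounded. A pair $(\rho,u)$ with $\rho\ge0$ and $\rho(1+u^2+\omega^2)\in L^1_{loc}$ is an {\bf entropy solution} if
\begin{equation}
\partial_t(\alpha\eta^\psi)+\partial_x(\alpha q^\psi)\le\alpha\rho\big\langle\theta\kappa\omega s\,(\psi(v)-u\psi'(v))-g\psi'(v)\big\rangle\label{ent}
\end{equation}
in distributions for every convex Lipschitz $\psi$. It takes given {\bf data} at the initial time if test functions need not vanish there, the usual initial term being added. It is {\bf bounded} if $|u|+\omega$ is bounded.
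\end{df}

Smooth solutions satisfy (\ref{ent}) with equality. For $\alpha=r^2$ the choices $\psi=\pm1,\pm v$ give (\ref{euler}). For bounded solutions all convex $\psi$ and all Lipschitz test functions may be used. The notion is invariant under the mirror symmetry $(x,u,g,\kappa)\mapsto-(x,u,g,\kappa)$ and under multiplication of $\alpha$ by a constant. It is also invariant under the scaling
\begin{equation}
x=x_*+lx',\quad t=t_*+\frac lVt',\quad(u,\omega)=V(u',\omega'),\quad g=\frac{V^2}lg'.\label{scale}
\end{equation}

The total energy is
$$\E=\int_{R_0}^\infty\Big(\frac12\rho u^2+\frac P{\gamma-1}\Big)r^2dr-\int_{R_0}^\infty\Big(g_0m+\frac{g_1}2m^2\Big)\frac{dr}{r^2},$$
and $\bar\E$ is its value at the equilibrium. Initial data $(\rho_0,u_0)$ are always measurable and bounded, with $\rho_0\ge0$, bounded support and positive mass.

\begin{df}
A {\bf global solution} is a pair $(\rho,u)$ on $t>0$, $r>R_0$, whose support is bounded on bounded time intervals, and which has the following property.

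1) If $R_0>0$, put $x=r-R_0$ and extend $\rho$ and $\alpha=r^2$ evenly, $u$ and $g$ oddly, to $x\in\mathbb R$. The extension is an entropy solution with the given data, and it is bounded on bounded time intervals.

2) If $R_0=0$, it is an entropy solution on $r>0$ with $\alpha=r^2$ and the given data. For almost every $t$ it has the initial mass, finite kinetic and internal energy, and $\E(t)\le\E(0)$. It is bounded on $\{t\le T,\ m\ge\mu\}$ for all $T,\mu>0$.
\end{df}

The reflection in 1) expresses the condition at the wall. In 2) we allow waves to focus at the center. In both cases the mass is conserved, so $\partial_tm=-r^2\rho u$. Hence the time derivative of the potential energy is $\int g\rho ur^2dr$. For $\psi=v^2/2$ the right-hand side of (\ref{ent}) is $-\alpha g\rho u$. Therefore $\E(t)\le\E(0)$ holds in case 1) as well.

We shall often use the following fact, in which $X(t)$ is a Lipschitz function.\\

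\textbullet\ {\it If $\rho=0$ for $r>X$ initially, and $u\le dX/dt$ on $\{r>X,\ \rho>0\}$, then $\rho=0$ for $r>X$ at later times.}\\

\noindent Indeed $\int(r-X)_+\rho r^2dr$ cannot increase. We call this the {\it confinement property}.

The next lemma is a quantitative form of the energy stability mentioned in Section 1. The use of Jensen's inequality in its proof follows an idea of Calvez, Carrillo and Hoffmann \cite{CCH}.

\begin{Lemma}\label{Lenergy}
Every state of mass $M$, with bounded support and finite kinetic and internal energy, satisfies
$$\int_{R_0}^\infty\Big(\rho u^2+(\rho+\bar\rho)(\omega-\bar\omega)^2\Big)r^2dr\le C(\E-\bar\E).$$
\end{Lemma}

{\bf Proof} Let $\Pi(\rho)=P/(\gamma-1)$ and $\Phi(r)=\int_R^r(g_0+g_1\bar m)r'^{-2}dr'$. By (\ref{equil}), $\Pi'(\bar\rho)=(-\Phi)_+$. An integration by parts gives
\begin{align*}
\E-\bar\E={}&\int\Big(\frac12\rho u^2+\Pi(\rho)-\Pi(\bar\rho)-\Pi'(\bar\rho)(\rho-\bar\rho)+\rho\Phi_+\Big)r^2dr\\
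&-\frac{g_1}2\int(m-\bar m)^2\frac{dr}{r^2}.
\end{align*}
By homogeneity and strict convexity, the three terms containing $\Pi$ add up to at least $c(\rho+\bar\rho)(\omega-\bar\omega)^2$. This settles Case A. In Case S it remains to bound the last integral by $C(\E-\bar\E)$.

Regard $\rho$, $\bar\rho$ and $J=\bar\rho/\rho$ as functions of the label $\mu$. Then
$$\int_0^\mu\frac{d\mu'}{\bar\rho}=\frac{\bar r(\mu)^3}3,\qquad\int_0^\mu J\frac{d\mu'}{\bar\rho}\le\frac{r(\mu)^3}3,\qquad\frac{d\bar P}{d\mu}=-\frac{g_1\mu}{\bar r^4}.$$
Fubini's theorem and Jensen's inequality yield
\begin{align*}
\int Pr^2dr=\int_0^M\bar PJ^{1-\gamma}\frac{d\mu}{\bar\rho}
&=\int_0^M\frac{g_1\mu}{\bar r^4}\int_0^\mu J^{1-\gamma}\frac{d\mu'}{\bar\rho}\,d\mu\\
&\ge\frac{g_1}3\int_0^M\frac\mu{\bar r}\Big(\frac{\bar r}r\Big)^{3\gamma-3}d\mu,
\end{align*}
with equality at the equilibrium. The potential energy is $-g_1\int_0^M\mu r^{-1}d\mu$. Hence, with oriented inner integrals,
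\begin{align*}
\E-\bar\E&\ge g_1\int_0^M\int_{\bar r(\mu)}^{r(\mu)}\mu\Big(1-\Big(\frac{\bar r(\mu)}{r'}\Big)^{3\gamma-4}\Big)\frac{dr'}{r'^2}\,d\mu\\
&=g_1\int_0^\infty\int_{m(r)}^{\bar m(r)}\mu\Big(1-\Big(\frac{\bar r(\mu)}r\Big)^{3\gamma-4}\Big)d\mu\,\frac{dr}{r^2}.
\end{align*}
Since $\bar m(r)/r^3$ is nonincreasing, $(\bar r(\mu)/r)^3\le\mu/\bar m(r)$ for $\mu<\bar m(r)$, and the reverse inequality holds for $\mu>\bar m(r)$. So the last inner integral is at least
$$\bar m^2\int_{m/\bar m}^1z(1-z^{\gamma-4/3})dz\ge c(m-\bar m)^2,$$
where we used $\gamma>4/3$.\hfill$\blacksquare$\\

In particular the kinetic and internal energy of a global solution of mass $M$ are bounded. So $m$ is locally H\"older continuous in $r$, and Lipschitz in $t$ with values in $L^1$. We use its continuous representative, and then $r(t,\mu)$ is defined for every $t$.\\

We turn to the truncated entropies. For a Lipschitz function $K(t,x)$ put
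$$\eta_K=\rho\langle(v-K)_+\rangle,\qquad q_K=\rho\langle(u+\theta\omega s)(v-K)_+\rangle.$$
Note that $\eta_K>0$ if and only if $\rho>0$ and $w_+>K$. A bounded entropy solution satisfies
\begin{gather}
\partial_t(\alpha\eta_K)+\partial_x(\alpha q_K)\le\alpha\rho\langle S\,1_{v>K}\rangle,\label{level}\\
S=\theta\kappa\omega s(\omega s-K)-g-\partial_tK-(u+\theta\omega s)\partial_xK.\nonumber
\end{gather}
To see this, take $\psi=(v-k)_+$ in (\ref{ent}), multiply the test function by a mollifier evaluated at $k-K(t,x)$, and integrate in $k$. For each state, $\eta_k$ and $q_k$ are $C^1$ in $k$. So we can integrate by parts in $k$ and pass to the limit by dominated convergence.

We deduce a comparison principle. Given Lipschitz functions $K_\pm$, put
$$\mathcal B_\pm=\partial_tK_\pm+(u\pm\theta\omega)\partial_xK_\pm\pm g+\theta\kappa\omega u.$$
Let $\Delta=\max\{w_+-K_+,\,w_--K_-,\,0\}$ where $\rho>0$, and $\Delta=0$ where $\rho=0$.

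\begin{Lemma}\label{Lcomp}
Consider a bounded entropy solution on a finite time interval, and a Lipschitz function $\varphi(t,x)\ge0$ with compact support in $x$. Suppose that $\Delta=0$ where $\nabla\varphi\ne0$, and that $\varphi\Delta=0$ for the data or on an initial time interval. Suppose also that, for some constant $C'$ and for both signs,
$$\mathcal B_\pm\ge-C'\Delta\quad\mbox{on }\{\varphi\rho>0,\ w_\pm>K_\pm\}.$$
Then $\varphi\Delta=0$.
\end{Lemma}

{\bf Proof} Here the constants may depend on the solution. If $v>K_+$, then $\omega(1-s)<\Delta$ and $\omega s-K_+=-u+O(\Delta)$. Hence $S=-\mathcal B_++O(\Delta)$, and on $\{\varphi>0\}$ the right-hand side of (\ref{level}) is at most $C\rho\Delta\,\nu\{\omega(1-s)<\Delta\}$. By the mirror symmetry the same holds for the entropy $\rho\langle(-v-K_-)_+\rangle$. The sum $\eta$ of the two entropies satisfies
$$\eta\ge\rho\langle(\Delta-\omega(1-s))_+\rangle\ge\frac{\rho\Delta}2\,\nu\{\omega(1-s)<\Delta/2\}.$$
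By (\ref{nu}) we get $\frac d{dt}\int\varphi\alpha\eta\,dx\le C\int\varphi\alpha\eta\,dx$, and Gronwall's lemma applies.\hfill$\blacksquare$

\section{Statement of the main result}

For $\ep>0$ let $\mathfrak U(\ep)$ be the set of all data of mass $M$ such that
$$\E-\bar\E\le\ep^{N+2},\qquad|u_0|+\omega_0\le\bar\omega+\ep,\qquad\rho_0=0\ \mbox{ for }r>R+\ep^2.$$
The three powers of $\ep$ describe a surface layer of thickness $\ep^2$, which has sound speed of order $\ep$ and mass of order $\ep^N$. We put $r_0=R_0$ in Case A, and we fix any $r_0\in(0,R/2)$ in Case S.

\begin{Theorem}\label{Tmain}
There are $\ep_0>0$ and $C$, depending only on the equilibrium and $r_0$, with the following property. If $0<\ep\le\ep_0$, every global solution with data in $\mathfrak U(\ep)$ satisfies, for $0\le t<\infty$,
\begin{align}
|r(t,\mu)-\bar r(\mu)|&\le C\ep^2&&(0<\mu\le M),\label{main1}\\
|u|+\omega&\le\bar\omega+C\ep&&(r\ge r_0).\label{main2}
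\end{align}
In particular $|R_F(t)-R|\le C\ep^2$ for all $t\ge0$.
\end{Theorem}

After a short transient the size of the motion is governed by the energy alone.

\begin{Theorem}\label{Tforget}
The constants $\ep_0$ and $C$ can be chosen so that the following also holds. Let $0<\ep\le\delta\le\ep_0$ and $t_1\ge0$. If a global solution with data in $\mathfrak U(\delta)$ satisfies $\E(t)-\bar\E\le\ep^{N+2}$ for almost every $t\ge t_1$, then (\ref{main1}) and (\ref{main2}) hold for $t\ge t_1+C\delta$. In particular
$$|R_F(t)-R|\le C\big(\E(0)-\bar\E\big)^{\frac{\gamma-1}{2\gamma-1}}\qquad(t\ge C\delta).$$
\end{Theorem}

These theorems are unconditional, because of the following result, proved in the Appendix.

\begin{Proposition}\label{Pexist}
In Cases A and S, all initial data admit a global solution.
\end{Proposition}

{\bf Remark} Data of mass $M$ belong to $\mathfrak U(\ep)$ as soon as $\|u_0\|_{L^\infty}$, $\|\omega_0-\bar\omega\|_{L^\infty}$ and $|R_F(0)-R|$ are small enough. So Theorem \ref{Tmain} and Proposition \ref{Pexist} give the Main Goal. They also continue the small motions of \cite{M1} to $T=\infty$ as entropy solutions near the equilibrium. Data of a slightly different mass are compared with the equilibrium of that mass, all constants being locally uniform in $M$.\hfill$\square$\\

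{\bf Remark} The power $\ep^2$ in (\ref{main1}) is sharp. Take $\rho_0=\bar\rho$, with $u_0=\ep$ on $(R-c\ep^2,R)$ and $u_0=0$ elsewhere. For small $c$ these data lie in $\mathfrak U(\ep)$. Let $\phi(\mu)\ge0$ be smooth and nondecreasing on $[0,M]$, supported in the labels of the moving layer, with integral $1$. Put $X(t)=\int\phi(m)\rho r^3dr\le R_F(t)$. Testing (\ref{euler}) with $\phi(m)$, we see that the pressure contributes nonnegatively to $X''$. So $X''\ge-g_+$, where $g_+$ bounds $g$ near the surface. Hence $R_F(\ep/g_+)\ge R+(\frac1{2g_+}-c)\ep^2$.\hfill$\square$\\

{\bf Remark} We do not prove uniqueness, a pointwise bound at the center of a star, or a pointwise lower bound for $\rho$. Interior cavities are not excluded, but by (\ref{main1}) their width is $O(\ep^2)$.\hfill$\square$

\section{Proof of the main result}

Consider a global solution of mass $M$ at a time when $\E-\bar\E\le\ep^{N+2}$, with $\ep$ small. Since $|\rho-\bar\rho|\le C|\omega-\bar\omega|(\omega+\bar\omega)^{N-3}$, Lemma \ref{Lenergy} gives, for each bounded interval $I$,
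\begin{equation}
\int_I|\rho-\bar\rho|r^2dr\le C\ep^{\frac N2+1}\Big(\int_I(\omega+\bar\omega)^{N-4}r^2dr\Big)^{1/2}.\label{L1}
\end{equation}
Let $r_c=(R_0+R)/2$. On $(R_0,r_c)$ we have $(\omega+\bar\omega)^{N-4}\le C(1+|\rho-\bar\rho|)$. Taking $I=(R_0,r)$ and using $N\ge4$, we obtain
\begin{equation}
|m-\bar m|\le C(\ep^6+\ep^3r^{3/2})\le C\ep^2(r+\ep^2)^2\qquad(r\le r_c).\label{inner}
\end{equation}
In Case S this bounds $m$ from below on $r\ge r_0/2$, so the solution is bounded there on bounded time intervals. In both cases there are constants $g_\pm$, depending only on the equilibrium, such that
$$0<g_-\le g\le g_+\qquad(r_c\le r\le R+1).$$

The essential step is the following estimate, which will be proved in the next section.

\begin{Lemma}\label{Lint}
There are constants $B$, $B_1$, $C$ such that the following holds for small $\ep$. If a global solution of mass $M$ satisfies $\E(t)-\bar\E\le\ep^{N+2}$ for almost every $t\ge t_1$, then
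$$|u|+\omega\le\bar\omega+C\ep\quad\mbox{where }r\ge r_0\mbox{ and }\bar\omega(r)\ge B_1\ep,$$
for $t\ge t_1+B\ep$. If the data belong to $\mathfrak U(\ep)$, this holds for all $t\ge0$.
\end{Lemma}

{\bf Proof of Theorem \ref{Tmain}} We first treat the surface layer, which Lemma \ref{Lint} does not cover. Define $r_1<r_2<R$ by $\bar\omega(r_1)=2B_1\ep$ and $\bar\omega(r_2)=B_1\ep$. Then $R-r_1\le C\ep^2$. Put
$$b=\frac{g_-}4,\qquad V=C_1\ep,\qquad\xi=\frac{b(r-r_1)}{V^2}.$$
For $C_1$ large we have $\xi\le1$ on $r\le R+\ep^2$. We also have $|u|+\omega\le V$ on $[r_1,r_2]$ for all time, and on $r\ge r_1$ at $t=0$. Fix $L_0\ge2$ with $\theta bL_0^2\ge2g_+$, and let
$$K_+=V(2-\xi),\qquad K_-=L_0V(4-\xi).$$
Let $\varphi(r)$ be a cut-off which vanishes for $r\le r_1$ and equals $1$ on $[r_2,R+1]$.

Suppose that $\rho=0$ for $\xi>3$ and $t\le T$. Where $\varphi\rho>0$ we have $K_+\le2V\le K_-\le4L_0V$. So for small $\ep$,
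$$|\theta\kappa\omega u|\le C(V+\Delta)^2\le g_-/2+C'\Delta.$$
Here and below $C'$ may depend on $\ep$, $T$ and the solution. If $w_+>K_+$, we use $u+\theta\omega\le w_+\le2V+\Delta$ and get
$$\mathcal B_+\ge-2b+g_--g_-/2-C'\Delta=-C'\Delta.$$
If $w_->K_-$, then $2u=w_+-w_-\le\Delta$, so that $u-\theta\omega=(1-\theta)u-\theta w_-\le\Delta-\theta L_0V$. Hence
$$\mathcal B_-\ge\theta bL_0^2-g_+-g_-/2-C'\Delta\ge-C'\Delta.$$
By Lemma \ref{Lcomp}, the gas in $r\ge r_1$ satisfies $w_\pm\le K_\pm$ for $t\le T$. In particular $u\le0$ for $\xi\ge2$, and the confinement property gives $\rho=0$ for $\xi>2$, $t\le T$.

On a bounded time interval $u$ is bounded in $r\ge r_1$, so the support needs a fixed positive time to pass from $\xi=2$ to $\xi=3$. Therefore the supposition holds for every $T$. We have proved (\ref{main2}) and
\begin{equation}
R_F(t)\le R+C\ep^2.\label{upper}
\end{equation}

Next we prove (\ref{main1}). For $r\ge r_c$ we apply (\ref{L1}) to $I=(r,R+C\ep^2)$ and use (\ref{main2}), (\ref{upper}). This gives
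$$|m-\bar m|\le C\ep^{\frac N2+1}\big((R-r)_++\ep^2\big)^{\frac{N-2}4}.$$
Together with (\ref{inner}) we find, for all $r$ and, by continuity, for all $t$,
$$|m-\bar m|\le C\ep^2\pi(r),\qquad\pi(r):=(r+\ep^2)^2\big((R-r)_++\ep^2\big)^{\frac N2-1}.$$
Extend $\bar m$ by $0$ to $r<R_0$, and let $d=C_2\ep^2$ with $C_2$ large. We claim that
\begin{equation}
\bar m(r-d)\le m(t,r)\le\bar m(r+d).\label{sandwich}
\end{equation}
The right inequality is trivial if $r+d\ge R$. The left one is trivial if $r-d\le R_0$, and follows from (\ref{upper}) if $r\ge R+d/4$. In the remaining cases $d\bar m/dr\ge c\pi(r)$ on the middle third of the interval between $r$ and $r\pm d$, with $c$ independent of $C_2$. So $|\bar m(r\pm d)-\bar m(r)|\ge cd\pi(r)/3$, which proves (\ref{sandwich}). Inverting (\ref{sandwich}) gives (\ref{main1}).\hfill$\blacksquare$\\

{\bf Proof of Theorem \ref{Tforget}} We keep the notations $r_1,r_2,V,\xi,\varphi$, defined by means of $\ep$, and we shift the time $t_1+B\ep$ to $0$. By Lemma \ref{Lint}, $|u|+\omega\le V$ on $[r_1,r_2]$ for $t\ge0$. By Theorem \ref{Tmain} with $\delta$, we have $R_F\le R+C\delta^2$ and $|u|+\omega\le C_3\delta$ on $r\ge r_1$, where $C_3\ge1$. So $|\theta\kappa\omega u|\le g_-/2$ there, if $\ep_0$ is small.

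Apply Lemma \ref{Lcomp} with
$$K_+=\max\{V(2-\xi),\ 2C_3\delta-g_-t/2\},\qquad K_-=C_3\delta.$$
The value $K_-$ is never exceeded, and both branches of $K_+$ give $\mathcal B_+\ge-C'\Delta$. Thus $w_+\le K_+$ in the gas. For $t\ge6C_3\delta/g_-$ this implies $w_+\le2V$ on $r\ge r_1$, and
$$u\le-\min\{V(\xi-2),\delta\}\quad\mbox{on }\{\xi\ge2,\ \rho>0\}.$$
Let $X(t)$ move with the velocity on the right, starting from $\xi=C\delta^2/\ep^2$, beyond the gas. It reaches $\xi=3$ within the time
$$\int_3^{C\delta^2/\ep^2}\frac{V^2}b\Big(\frac1{V(\xi-2)}+\frac1\delta\Big)d\xi\le C\delta.$$
By the confinement property, there is $t_2\le C\delta$ such that $\rho=0$ for $\xi>3$, $t\ge t_2$.

Now apply Lemma \ref{Lcomp} again, starting just after $t_2$, with $K_+=2V$ and
$$K_-=L(t)V(4-\xi),\qquad L(t)=L_0+\frac{4V}{\theta b(t-t_2)}.$$
This time $K_+$ is never exceeded. Where $w_->K_-$ we have $u\le0$ and $u-\theta\omega\le-\theta LV$, so
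$$\mathcal B_-\ge4VL'+\theta bL^2-2g_+\ge\theta bL_0^2-2g_+\ge0.$$
Hence (\ref{main2}) and (\ref{upper}) hold for $t\ge t_2+V$, and (\ref{main1}) follows as before.\hfill$\blacksquare$

\section{Local estimate of entropy solutions}

It remains to prove Lemma \ref{Lint}. We derive it from an estimate on a box of unit size.

\subsection{Notations}

Let $Q=(t_0,1)\times(-1,1)$ with $0\le t_0<1$, and let $(\rho,u)$ be a bounded entropy solution on $Q$. Let $y$ be a Lagrangian mass coordinate, that is, a Lipschitz function with
$$\partial_xy=\alpha\rho,\qquad\partial_ty=-\alpha\rho u.$$
Given $\Lambda\ge1$, $0\le\ell\le\Lambda$ and $1\le\bar k\le\Lambda$, we assume the following.

\medskip
(H1) $\Lambda^{-1}\le\alpha\le\Lambda$, $|\kappa|\le\ell$, $|g|\le\ell$, and $\int_{-1}^1\rho(1+u^2+\omega^2)dx\le\Lambda$ for almost every $t$.

(H2) $y(t,-1)\le-3/4$ and $y(t,1)\ge3/4$ for all $t$.

(H3) Either $t_0=0$, or the solution takes data at $t_0$ with $|u|+\omega\le\bar k$.
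\medskip

\noindent We put
$$D(z)=\{(t,x)\in Q\ |\ t-2|y|>z\}.$$
In Lemma \ref{Lloc} and its proof, the constants depend only on $\Lambda$ and $\gamma$, and not on the supremum of the solution. Note that $|y|\le\Lambda^2$. Also $1-|x|\ge c$ on $D(0)$, by (H1), (H2) and H\"older's inequality.

\subsection{Goal of this Section}

\begin{Lemma}\label{Lloc}
Assume (H1)--(H3).

1) We have $|u|+\omega\le C$ on $D(1/4)$.

2) There is $c_*>0$ such that, if $0<h\le1$, $\ell\le\Lambda h$, $|x-y|\le1/64$ on $Q$, and
$$\iint_Q\rho\,(|u|+\omega-\bar k)_+^2\le c_*h^{N+1},$$
then $|u|+\omega\le e^{8\ell}(\bar k+h)$ on $D(1/2)$.
\end{Lemma}

Let us check that this implies Lemma \ref{Lint}. We shall choose $B\ge1$ large and $h_0$ small, and put $B_1=B/h_0$. Take $r_*\ge r_0$ with $V:=\bar\omega(r_*)\ge B_1\ep$, and let
$$h=\frac{B\ep}V\le h_0,\qquad l=hV^2.$$
We use the scaling (\ref{scale}) centered at $r_*$, and normalize $\alpha$ to be $1$ at the center. In Case A we work with the reflected solution, so the box may cross the wall. In Case S it lies in $r>r_0/2$ for small $h_0$.

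The unit of time is $l/V=B\ep$. We let the top of $Q$ correspond to an arbitrary time $t^*>t_1+B\ep$, and take $t_0=0$. If the data lie in $\mathfrak U(\ep)$, we allow any $t^*>0$, and take $t_0=(1-t^*/(B\ep))_+$.

Since $\bar\omega^2$ is Lipschitz, in the new variables we have
$$|\bar\omega-1|,\ |\alpha-1|,\ |\kappa|,\ |g|\le C_4h=:\ell.$$
Put $\bar k=1+(C_4+1)h$, and require $(C_4+1)h_0\le1/2$. Then (H3) holds, because $\ep/V\le h$. Lemma \ref{Lenergy} becomes
\begin{equation}
\int_{-1}^1\Big(\rho u^2+(\rho+\bar\rho)(\omega-\bar\omega)^2\Big)dx\le\frac{C\ep^{N+2}}{V^Nl}=CB^{-N-2}h^{N+1}.\label{small}
\end{equation}
So (H1) and $\ell\le\Lambda h$ hold with a $\Lambda$ independent of $B$ and $h_0$. Moreover
$$\int_{-1}^1\big(|\alpha\rho-1|+\alpha\rho|u|\big)dx\le C(h_0+B^{-1}).$$
This controls both the oscillation of $y-x$ in $x$ and the time derivative of its mean. Hence a suitable choice of the additive constant in $y$ gives $|x-y|\le1/64$, for $h_0$ small and $B$ large. In particular (H2) holds.

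Finally $(|u|+\omega-\bar k)_+\le|u|+|\omega-\bar\omega|$, so (\ref{small}) gives the last hypothesis of part 2) for large $B$. We conclude that $|u|+\omega\le\bar\omega+Ch$ on $D(1/2)$, which contains $Q\cap\{t>3/4,\ |x|<1/16\}$. In the original variables the error is $ChV=CB\ep$. Varying $r_*$ and $t^*$, we obtain Lemma \ref{Lint}.

\subsection{Interaction estimates}

The first estimate is a standard consequence of the interaction identity (see \cite{GP}).

\begin{Proposition}\label{Pinter}
Let $(\eta_i,q_i)$, $i=1,2$, be bounded vector fields with compact support in $\mathbb R^2$, such that $F_i=\partial_t\eta_i+\partial_xq_i$ are finite measures. Then
$$\Big|\iint(\eta_1q_2-\eta_2q_1)\Big|\le\|F_1\|\,\|\eta_2\|_{L^\infty_tL^1_x}+\|F_2\|\,\|\eta_1\|_{L^\infty_tL^1_x}.$$
If $\eta_i\ge0$ and $F_i\le f$ with $0\le f\in L^1$, the right-hand side is at most $4\|f\|_{L^1}^2$.
\end{Proposition}

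{\bf Proof} By mollification we may assume smoothness. Then we integrate in $t$ the identity
\begin{align*}
\frac d{dt}\iint_{x<x'}\eta_1(x)\eta_2(x')={}&\int(\eta_1q_2-\eta_2q_1)dx\\
&+\iint_{x<x'}\big(F_1(x)\eta_2(x')+\eta_1(x)F_2(x')\big).
\end{align*}
In the special case we have $\int\eta_idx\le\|f\|_{L^1}$. Also $\|F_i\|\le2\|f\|_{L^1}$, since $F_i$ has total mass zero.\hfill$\blacksquare$\\

Apply this to $\chi\alpha(\rho,\rho u)$ and $\chi\alpha(\rho u,\rho u^2+P)$, where $\chi=(1-x^2)1_Q$. By (H1) and the equations, all four norms are bounded. The determinant is $\chi^2\alpha^2\rho P$, so
\begin{equation}
\iint_{D(0)}\rho P\le C.\label{rhoP}
\end{equation}

Now we introduce the cut-offs. Suppose that $\beta>0$ and $k_*\ge\bar k$ satisfy
\begin{equation}
|x-y|\le\beta k_*/4\quad\mbox{on }Q,\label{xy}
\end{equation}
and put
$$\zeta_\pm=t-2|y|\mp\frac4{k_*}(x-y).$$
Then $D(z+\beta)\subset\{\zeta_\pm>z\}\subset D(z-\beta)$. Put also $\omega_*=1/(6\Lambda)$ and
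$$W_\pm=e^{-4\ell(1\pm x)}w_\pm,\qquad\sigma_k^\pm=\min\Big\{1,\frac{(W_\pm-k)_+}\omega\Big\},$$
$$Y_\pm(k,z)=\iint_{\{\zeta_\pm>z,\ \omega>\omega_*\}}\rho P\,(\sigma_k^\pm)^p,$$
with $\sigma_k^\pm=0$ in the vacuum. The point of the next inequality is that thin gas does not appear on its right-hand side.

\begin{Proposition}\label{Pstep}
For $k\ge k_*$, $z\ge\beta$, $0<\tau\le1$ and $h>0$, we have
$$h\iint_{\{\zeta_\pm>z+\tau\}}\rho P\,(\sigma_{k+2h}^\pm)^{2p}\le C\Big(\frac1\tau+\frac\ell h\Big)^2Y_\pm(k,z)^2.$$
\end{Proposition}

{\bf Proof} By the mirror symmetry it suffices to treat the sign $+$, which we omit. Let
$$K_i=(k+ih)e^{4\ell(1+x)}\quad(i=1,2),\qquad\varphi=\min\{1,(\zeta-z)_+/\tau\}.$$
We shall apply Proposition \ref{Pinter} to the fields $\varphi\alpha(\eta_{K_i},q_{K_i})$, extended by zero outside $Q$. The boundary of $Q$ makes no positive contribution to their divergence. Indeed $\varphi$ vanishes near $x=\pm1$, and the contribution at $t=1$ is nonpositive. At $t=t_0$ either $\varphi$ or the initial entropy vanishes, by (H3). Let $K$ be one of the $K_i$, and write $\eta=\eta_K$, $q=q_K$.

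First we estimate the source in (\ref{level}). If $v>K$, then $u+\theta\omega s\ge K-\omega$, so
$$S\le\ell\big(\omega(\omega+K)+1-4K(K-\omega)\big).$$
As $K\ge1$, this is nonpositive for $\omega\le K/2$. For $\omega>K/2$ it is at most $C\ell\omega^2$. By (\ref{nu}), $\nu\{v>K\}\le C\sigma_k^{p-1}$. Where this measure is not zero we have $W>k+h$, and hence $1/\sigma_k\le1+\omega/h$. Since $\rho\ge c\omega$ for $\omega>1/2$, we get
\begin{equation}
\rho\langle S1_{v>K}\rangle\le C(1+\ell/h)\,\rho P\sigma_k^p\,1_{\omega>\omega_*}.\label{src}
\end{equation}

Next we estimate the term produced by the cut-off. It is $\tau^{-1}\alpha\Gamma1_{z<\zeta<z+\tau}$, where
$$\Gamma=\eta\,\partial_t\zeta+q\,\partial_x\zeta=\eta-\frac4{k_*}q+\Big(\frac4{k_*}-2\sgn y\Big)\alpha\rho(q-u\eta).$$
The function $(v-K)_+$ is nondecreasing and $1$-Lipschitz. Therefore
$$0\le q-u\eta=\theta\rho\omega\langle s(v-K)_+\rangle\le\min\{\omega\eta,P\},$$
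and
$$\Gamma\le\Big(1-\frac{4u}{k_*}\Big)\eta+6\Lambda\rho\min\{\omega\eta,P\}.$$
We may assume $\eta>0$, so that $u>k_*-\omega$. There are three cases.

(i) If $\omega\le\omega_*$, then $u\ge k_*/2$ and $6\Lambda\rho\omega\le1$. So $\Gamma\le0$.

(ii) If $\omega>\omega_*$ and $u\ge K$, then $\Gamma\le6\Lambda\rho P$ and $\sigma_k\ge e^{-8\ell}$.

(iii) If $\omega>\omega_*$ and $u<K$, then $\Gamma\le(1+4\omega+6\Lambda\rho\omega)\eta$, and $\eta\le C\rho\omega\sigma_k^p$ by (\ref{nu}).

\noindent In all cases $\Gamma\le C\rho P\sigma_k^p1_{\omega>\omega_*}$. Together with (\ref{src}), this bounds the divergence of both fields from above by a function $f\ge0$ with
$$\|f\|_{L^1}\le C(1/\tau+\ell/h)\,Y(k,z).$$

Finally we estimate the determinant. With $\psi_i(v)=(v-K_i)_+$ and $v'=u+\omega s'$, the quantity $\eta_{K_1}q_{K_2}-\eta_{K_2}q_{K_1}$ equals
$$\theta\rho^2\omega\iint_{s<s'}(s'-s)\big[\psi_1(v)\psi_2(v')-\psi_1(v')\psi_2(v)\big]d\nu\,d\nu.$$
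The bracket is nonnegative if $v\le K_2$, and equals $(K_2-K_1)\omega(s'-s)$ if $v>K_2$. By (\ref{nu}) the determinant is at least $ch\rho P\sigma_{k+2h}^{2p}$. Now Proposition \ref{Pinter} gives the assertion.\hfill$\blacksquare$

\subsection{Proof of Lemma \ref{Lloc}}

We first gain integrability by finitely many steps, using both Riemann invariants together. Put
$$U(k,z)=\iint_{D(z)\cap\{\max W_\pm>k\}}\rho P.$$

\begin{Proposition}\label{Pmom}
For each $j\in\mathbb N$ we have
$$U(k,1/8)\le C_jk^{-j}\quad(k\ge1),\qquad\iint_{D(1/8)}\rho P\omega^j\le C_j.$$
\end{Proposition}

{\bf Proof} Let $\beta=1/(24j)$ and $k_*=4(1+\Lambda^2)/\beta$, so that (\ref{xy}) holds. We have $\omega\le e^{8\ell}\max W_\pm$. So, where $\max W_\pm>4k$, the sign which attains the maximum gives $\sigma_{3k}^\pm\ge e^{-8\ell}/4$. We apply Proposition \ref{Pstep} for both signs, with $h=k$, $\tau=\beta$, and $z+\beta$ in place of $z$. Using (\ref{rhoP}), we get
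$$U(4k,z+3\beta)\le C_jk^{-1}U(k,z)^2\le C_jk^{-1}U(k,z)\qquad(k\ge k_*,\ z\ge0).$$
Repeating this $j$ times from $z=0$ gives the first bound for large $k$, and (\ref{rhoP}) gives it for the other $k$. The second bound follows from the first one with $j+1$.\hfill$\blacksquare$\\

Now we iterate infinitely often, for each sign separately.

\begin{Proposition}\label{Piter}
Let $z\in\{1/8,1/4\}$ and $\beta=z/4$, and suppose that (\ref{xy}) holds with some $k_*\ge\bar k$. Let $0<h\le1$ and $\ell\le\Lambda h$. There is $c_0=c_0(\Lambda,\gamma)>0$ such that
$$Y_\pm(k_*,z+\beta)\le c_0h^{2p}\quad\mbox{implies}\quad W_\pm\le k_*+h\ \mbox{ on }D(2z).$$
\end{Proposition}

{\bf Proof} We omit the sign. For $n\ge0$ put
$$k_n=k_*+(1-2^{-n})h,\qquad z_n=z+(3-2^{1-n})\beta,\qquad Y_n=Y(k_n,z_n),$$
and $h_n=(k_{n+1}-k_n)/3$. Let $\Omega_n=\{\zeta>z_{n+1},\ \omega>\omega_*,\ W>k_{n+1}\}$, which is a subset of $D(1/8)$. On $\Omega_n$ we have
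$$\sigma_{k_n+2h_n}\ge\max\{\sigma_{k_{n+1}},\ \omega_*h_n/\omega\}.$$
Hence Proposition \ref{Pstep}, with $\tau=z_{n+1}-z_n$, gives
$$\iint_{\Omega_n}\rho P\sigma_{k_{n+1}}^p\omega^{-p}\le Ch_n^{-p}\iint_{\Omega_n}\rho P\sigma_{k_n+2h_n}^{2p}\le C^{n+1}h^{-p-1}Y_n^2.$$
By H\"older's inequality and Proposition \ref{Pmom},
\begin{align*}
Y_{n+1}&\le\Big(\iint_{\Omega_n}\rho P\sigma_{k_{n+1}}^p\omega^{-p}\Big)^{4/5}\Big(\iint_{\Omega_n}\rho P\omega^{4p}\Big)^{1/5}\\
&\le C^{n+1}\big(h^{-p-1}Y_n^2\big)^{4/5}.
\end{align*}
Thus $Z_n=h^{-2p}Y_n$ satisfies
$$Z_{n+1}\le C^{n+1}h^{(2p-4)/5}Z_n^{8/5}\le C^{n+1}Z_n^{8/5},$$
because $p\ge2$. If $Z_0$ is small, induction gives $Z_n\le C^{-5n/3}Z_0\to0$. Then $Y(k_*+h,z+3\beta)=0$. We apply Proposition \ref{Pstep} once more, with arbitrarily small increments. Its left-hand side includes the thin gas, so $W\le k_*+h$ on $\{\zeta>z+3\beta\}\supset D(2z)$.\hfill$\blacksquare$\\

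To prove part 1) of Lemma \ref{Lloc}, take $z=1/8$, $h=1$ and $k_*$ large. Then (\ref{xy}) holds, and $Y_\pm(k_*,z+\beta)\le U(k_*,1/8)\le C/k_*\le c_0$. So Proposition \ref{Piter} bounds $|u|+\omega=\max w_\pm$ on $D(1/4)$.

To prove part 2), take $z=1/4$ and $k_*=\bar k$. Then (\ref{xy}) follows from $|x-y|\le1/64$. By part 1), $\omega\le C$ on $D(1/4)$. Since $p\ge2$, this gives
$$Y_\pm(\bar k,z+\beta)\le C\iint_Q\rho\,(|u|+\omega-\bar k)_+^2\le Cc_*h^{N+1}.$$
As $N+1=2p$, Proposition \ref{Piter} applies when $c_*$ is small. Lemma \ref{Lloc} is proved, and with it Theorems \ref{Tmain} and \ref{Tforget}.\\

\noindent{\bf\Large Appendix}\medskip

We prove Proposition \ref{Pexist}. Two known results on the plane equations ($\alpha=1$, $g=0$) are used. They are due to Lions, Perthame and Souganidis \cite{LPS}, after DiPerna \cite{DP} and Ding, Chen and Luo (see \cite{DCL}).

\medskip
(E) {\it Bounded data on $\mathbb R$ admit an entropy solution for $t>0$ such that $|u|+\omega$ does not exceed its initial supremum.} It is a limit of viscous approximations, which preserve the symmetry ``$\rho$ even, $u$ odd''.

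(C) {\it Suppose that $|u^n|+\omega^n$ is uniformly bounded on an open set, and that $\partial_t\eta^\psi+\partial_xq^\psi$ is relatively compact in $H^{-1}_{loc}$ along the sequence, for all smooth $\psi$. Then a subsequence of $(\rho^n,\rho^nu^n)$ converges almost everywhere.}
\medskip

By Murat's lemma \cite{Mu}, the second hypothesis of (C) holds if, for smooth convex $\psi$, these distributions are bounded above by a locally bounded sequence of measures.\\

\noindent{\bf A. Existence outside a solid ball}\medskip

Let $R_0>0$ and $g_0,g_1\ge0$, and let $M$ denote the mass of the data. We work with the reflected variables. Inequality (\ref{ent}) is equivalent to
$$\partial_t\eta^\psi+\partial_xq^\psi\le\Sigma^\psi:=-\kappa u\rho\,\partial_\rho\eta^\psi-g\,\partial_u\eta^\psi,$$
where $\eta^\psi$ is regarded as a function of $(\rho,u)$.

{\bf Local existence.} We use fractional steps, in the spirit of \cite{DCL} and \cite{MT}. Given a small $\tau>0$ and the state at a time $t_j$, we solve the plane equations by (E). We choose a Lebesgue point $t_{j+1}\in(t_j+\tau/2,t_j+\tau)$ of $t\mapsto(\rho,\rho u)\in L^1(\mathbb R)$, and put $\tau_j=t_{j+1}-t_j$. At $t_{j+1}$ we replace $(\rho,u)$ by $(\rho e^{-\tau_j\kappa u},u-\tau_jg)$. Here $g$ is computed from the current density, with $\min\{m,M\}$ in place of $m$.

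In one step, $k=\sup(|u|+\omega)$ grows by at most $C\tau_j(1+k^2)$. So the approximations $\mathbf U^\tau=(\rho,\rho u)$ and their supports are uniformly bounded on a time interval whose length depends only on the initial value of $k$. For smooth $\psi$, the jump of $\eta^\psi$ at $t_{j+1}$ is $\tau_j\Sigma^\psi+O(\tau_j^2)$. By (C), a subsequence of $\mathbf U^\tau$ converges almost everywhere to some $\mathbf U$.

To pass to the limit in the jumps, put $\tilde{\mathbf U}^\tau(t)=\mathbf U^\tau(t_{j+1}-0)$ for $t_j<t<t_{j+1}$. By the plane equations, $\tilde{\mathbf U}^\tau-\mathbf U^\tau\to0$ weakly. For the strictly convex entropy $\eta^*=\rho u^2/2+P/(\gamma-1)$ we have
$$\iint\eta^*(\tilde{\mathbf U}^\tau)\le\iint\eta^*(\mathbf U^\tau)\to\iint\eta^*(\mathbf U).$$
Hence $\tilde{\mathbf U}^\tau\to\mathbf U$ in measure, and $\mathbf U$ satisfies (\ref{ent}), first for smooth and then for all convex $\psi$. It conserves mass, so the truncation of $m$ is inactive.

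{\bf Continuation.} We use an invariant region of the type found by Tsuge \cite{Tsuge}. For $x>0$ put
$$K_+=k(t),\quad K_-=k(t)\Big(\frac{R_0}r\Big)^{2\theta},\quad k(t)=k(0)+\frac{g_0+g_1M}{R_0^2}\,t,\eqno(A.1)$$
and for $x<0$ exchange $K_+$ and $K_-$. Let $x>0$. If $w_+>K_+$, then $2u\ge-\Delta$, so $\mathcal B_+\ge-C'\Delta$. If $w_->K_-$, then $K_-=\omega-u+O(\Delta)$. Since $\partial_tK_-\ge g$ and $\partial_xK_-=-\theta\kappa K_-$, we get
$$\mathcal B_-\ge\theta\kappa(\theta\omega^2-\theta\omega u+u^2)-C'\Delta\ge-C'\Delta.$$
The case $x<0$ is symmetric. For $k(0)$ large, Lemma \ref{Lcomp} gives $|u|+\omega\le k(t)$ as long as the solution exists. Restarting at Lebesgue points in time, we obtain a global solution.\\

\noindent{\bf B. Existence for a star}\medskip

Consider Case S. Let $(\rho^a,u^a)$ be a solution from Appendix A with core radius $a>0$, $g_0=0$, and the data restricted to $r>a$. We extend it by zero and let $a\to0$. We fix $T$ and consider $t\le T$; a diagonal argument then removes this restriction. The constants below do not depend on $a$.

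{\bf Energy bound.} Let $I=\int(\rho^a)^\gamma r^2dr$. By H\"older's inequality,
$$m^a\le\min\{M,\ CI^{1/\gamma}r^{3-3/\gamma}\}.\eqno(B.1)$$
So the potential energy is at least $-CI^{1/(3\gamma-3)}$. As $3\gamma-3>1$, the energy inequality bounds $I$ and the kinetic energy. Consequently $\int\rho^ar^3dr\le C$ and the $m^a$ are equicontinuous. A subsequence converges locally uniformly to a function $m$.

{\bf Pointwise bound.} Let $0<\mu<M$. By these estimates there are $0<r'<r''$ and $d>0$ such that $m^a(t,r')\le\mu-d$ and $m^a(t,r'')\ge\mu+d$ for small $a$. We map $(r',r'')$ onto $(-1,1)$ by (\ref{scale}) with $V=1$, and normalize $\alpha$ so that $y=(m^a-\mu)/d$. Part 1) of Lemma \ref{Lloc}, with all positions of the top of $Q$, gives
$$|u^a|+\omega^a\le C\quad\mbox{on }\{|m^a-\mu|<d/8\}.$$
Next we apply Lemma \ref{Lcomp} with the barriers (A.1), where $R_0$ is replaced by $r'$ and $k(0)$ is large. For $\varphi$ we take a function of $m^a$ which rises from $0$ to $1$ on $[\mu-d/8,\mu]$, cut off beyond the gas. This bounds $|u^a|+\omega^a$ uniformly on $\{m^a\ge\mu\}$. By the confinement property, the supports are uniformly bounded too.

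By (C), a subsequence of $(\rho^a,\rho^au^a)$ converges almost everywhere on the open set $\{m>0\}$. This defines $(\rho,u)$ there, and we put $\rho=0$ on $\{m=0\}$.

{\bf Passage to the limit.} We must exclude concentration near $\{m=0\}$. For this we use the cubic estimate of \cite{LPT} and \cite{LW}:
$$\int_0^T\!\!\int_J\rho^a(|u^a|+\omega^a)^3dr\,dt\le C_J\quad\mbox{for compact }J\subset(0,\infty).\eqno(B.2)$$
Here is its proof in our setting, with the index $a$ omitted. Let $\chi(r)\in[0,1]$ be smooth and nondecreasing, with $\chi=0$ near $0$ and $\chi'>0$ on $J$. Extend it oddly in $x=r-a$. Test (\ref{ent}) for $\psi=(\pm v)_+^2$ with $1\mp\chi$, and add. The source for $\psi=v^2$ is $-2\alpha g\rho u$, whose integral is a change of potential energy. For $\psi=v|v|$ the geometric part of the source has the favorable sign, because
$$\langle s(\psi-u\psi')\rangle=\langle s\sgn(v)(\omega^2s^2-u^2)\rangle=\langle|s|(\omega^2s^2-u^2)_+\rangle\ge0.$$
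Its gravitational part is bounded by the mass and the energy, since $\chi g$ is bounded. Hence $\iint r^2\chi'q^{v|v|}\le C$. As $u\langle v|v|\rangle\ge0$, we have $q^{v|v|}\ge\theta\rho\langle|v|^3\rangle\ge c\rho(|u|+\omega)^3$, and (B.2) follows.

For Lipschitz $\psi$, all terms of (\ref{ent}) are bounded on $J$ by $C\rho(1+|u|+\omega)^2$. By (B.2) and H\"older's inequality, their integrals over $\{m\le\mu\}$ are $O(\mu^{1/3})$ as $a\to0$. On $\{m>\mu\}$ they converge boundedly. So $(\rho,u)$ is an entropy solution with the given data.

Its mass function is $m$, and its total mass is $M$. The potential energies converge by (B.1), so Fatou's lemma gives $\E(t)\le\E(0)$ for almost every $t$. The pointwise bounds and the bound on the support pass to the limit. Thus $(\rho,u)$ is a global solution.\hfill$\blacksquare$

\end{document}
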